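# The Nonlinear Stability of the Partially Locked State for the Kuramoto Model

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the partially locked state of the infinite-$N$ Kuramoto model is nonlinearly stable for every even, unimodal frequency density and every supercritical coupling. Mirollo and Strogatz showed that this state is linearly neutral. Later nonlinear theorems require the density to be analytic or to have more than four derivatives, and they require the perturbation to be smooth in the frequency. Here the density need not be continuous, and the perturbation is merely measurable. The amplitude of the order parameter stays near Kuramoto's value for all time, and it converges to that value under a natural condition on the atoms of the initial state. The result follows from a stability criterion valid for all densities of bounded variation, symmetric or not. The proof compares the true dynamics with a linear system that is damped by the perturbation itself.

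## 1. Introduction

When oscillators with different natural frequencies are coupled strongly enough, some of them adopt a common rhythm while the rest slip past. The model of Kuramoto [1975, 1984] is the standard description of this phenomenon. For an even, unimodal distribution of frequencies it predicts a branch of partially locked states above a critical coupling. Kuramoto expected these states to be stable, and the long effort to prove it is reviewed by Strogatz [2000] and Dietert and Fernandez [2018].

Mirollo and Strogatz [2007] found the spectrum of the linearization for every continuous, even, unimodal density on an interval or on the line. There is no spectrum in the right half-plane, but the whole imaginary axis is present as soon as some oscillators drift. They left open whether the nonlinear terms preserve stability, and whether phase mixing makes the order parameter relax.

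Both questions have since been answered for smooth data. Following work on the incoherent state [Chiba 2015; Dietert 2016; Fernandez et al. 2016], Dietert, Fernandez and Gérard-Varet [2018] proved Landau damping to partially locked states for analytic densities. Dietert [2017] extended this to densities with more than $9/2$ derivatives in a weighted Sobolev space, and perturbations with more than $3/2$ one-sided derivatives in the frequency. These are the results closest to ours. They do not cover the triangular density, a truncated Gaussian or a histogram. Other methods treat full locking at large coupling [Carrillo et al. 2014; Morales and Poyato 2023].

In this paper we answer both questions with no smoothness assumption, in the state space of Mirollo and Strogatz. The theorem covers all of their densities, and in fact every even, unimodal density. It is a local theorem, and unlike the smooth theory it gives no pointwise decay rate.

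The obstacle is a resonance. If the density jumps at a drifting frequency, the linear response kernel decays only like $1/t$. A small periodic forcing can then produce a linear response that grows like $\log t$, although the true response is bounded. So the linearization is not a uniformly valid approximation. We replace it by a linear system with an extra damping equal to the current size of the perturbation. This damping imitates the nonlinear saturation. It is also a similarity transformation, so it preserves the linear stability estimates. The remaining error is bounded by maximal functions, and it is small unless the perturbation resonates with a jump. The divergence of the linear response rules out precisely that.

Several ingredients are borrowed. The Möbius form of the flow comes from Watanabe and Strogatz [1994] and Marvel et al. [2009], and continuation in the frequency from Ott and Antonsen [2008, 2009]. The reduction to a Volterra equation goes back to Strogatz et al. [1992], and Dietert [2017] also moves part of the nonlinearity into the kernel. Section 6 sharpens the analysis of the characteristic functions by Mirollo and Strogatz [2007].

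Section 2 fixes notation, and Section 3 reduces the dynamics to an equation for the order parameter. Section 4 proves the main theorem from two propositions, which are established in Sections 5 and 6. Section 7 treats stability in the strong metric.

## 2. The Infinite-$N$ Kuramoto Model

Let $g$ be a probability density on $\mathbb R$. We assume that $g$ has bounded variation, and write $|dg|$ for its variation measure. Every bounded unimodal density qualifies; unbounded ones are treated at the end of Section 6.

A state $\rho$ is a measurable family of probability measures $\rho_\omega$ on the circle. Each $\rho_\omega$ is transported by

$$\dot\theta=\omega+K\,\mathrm{Im}(re^{-i\theta}),\qquad r=\iint e^{i\theta}\,d\rho_\omega(\theta)\,g(\omega)\,d\omega .$$

Solutions exist for all time, are unique, and have continuous $r(t)$ [Lancellotti 2005]. We use the metric

$$d(\rho,\tilde\rho)=\int W(\rho_\omega,\tilde\rho_\omega)\,g(\omega)\,d\omega ,$$

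where $W$ is the Wasserstein-1 distance for chordal length. It induces the same topology as the norm used by Mirollo and Strogatz, since both induce convergence in measure of maps into the compact space of probability measures.

A *special positive state* $\rho^*$ is a fixed state with order parameter $R>0$ whose locked oscillators all sit at their stable phases $\arcsin(\omega/KR)$. For even, unimodal $g$ it is determined by

$$K^{-1}=\int_{-1}^1\sqrt{1-s^2}\,g(KRs)\,ds .$$

The right side is continuous and non-increasing in $KR$, and strictly decreasing wherever it lies below its initial value. So there is exactly one solution for each $K>K_c=2/\pi g(0+)$.

Fix a special positive state, for a general $g$, and rescale time so that $KR=1$. For $\omega=x+i\eta$ with $\eta\ge0$, put

$$\kappa=\sqrt{1-\omega^2},\qquad z_*=\kappa+i\omega,\qquad \sigma=\mathrm{Re}\,\kappa,\qquad D=1-|z_*|^2 ,$$

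where $\sigma>0$ for $\eta>0$. For real $a$ with $|a|>1$ we have $\kappa(a)=-i\Omega_a$, where $\Omega_a=\mathrm{sgn}(a)\sqrt{a^2-1}$. From $1/z_*=\kappa-i\omega$ we get

$$\sigma D=\eta(1+|z_*|^2),\qquad \mathrm{Re}\,z_*\le\sigma|z_*| . \tag{1}$$

The measure $\rho^*_\omega$ is the Poisson measure centered at $z_*(\omega)$, which is a point mass when $|\omega|\le1$. Thus $\int h\,d\rho^*_\omega=h(z_*)$ for $h$ holomorphic near the closed disc, and

$$K^{-1}=\int z_*\,g\,d\omega . \tag{2}$$

**Definition.** *A state is admissible if, for almost every $\omega$, the measure $\rho_\omega$ has no atoms, except possibly one at the stable phase when $|\omega|\le KR$.*

Every state with a density is admissible, and so is any mixture of such a state with $\rho^*$.

## 3. Perturbations of Special Positive States

To remove the rotational symmetry, we let the reference frame relax toward the order parameter. Given a solution, define $\varphi$ and $u=u_1+iu_2$ by

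$$u=Kre^{-i\varphi}-1,\qquad \dot\varphi=u_2,\qquad \varphi(0)=0,$$

and set $u=0$ for $t<0$. Then $z=e^{i(\theta-\varphi)}$ satisfies

$$\dot z=i\omega z+\tfrac12(1-z^2)+E(z;u),\qquad E(z;u)=\tfrac12(u-\bar uz^2)-iu_2z . \tag{3}$$

We now regard $u$ as an arbitrary piecewise continuous *input* with $|u|\le K+1$. Let $\Phi_{t,s}$ be the flow of (3), with $\omega$ allowed to be complex.

**Proposition 1.** *For $\eta\ge0$ and $t\ge s$, the Möbius map $\Phi_{t,s}$ sends the open and closed unit discs into themselves, and it is an automorphism when $\eta=0$. It depends holomorphically on $\omega$. Its pole is at $1/\beta$, where $\beta$ is holomorphic in $\omega$ and $|\beta|<1$. On the closed disc,*

$$|\Phi_{t,s}(z)-\Phi_{t,s}(\tilde z)|\le2e^{-\eta(t-s)} . \tag{4}$$

**Proof.** We have $\Phi_{t,s}(z)=n/v$, where

$$\dot n=i(\omega-u_2)n+\tfrac12(1+u)v,\qquad \dot v=\tfrac12(1+\bar u)n,\qquad (n,v)(s)=(z,1).$$

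Since $\frac{d}{dt}(|v|^2-|n|^2)=2\eta|n|^2$, the function $v$ is nonzero for $|z|\le1$, and $|v|^2\ge1-|z|^2$. This gives everything except (4). The Wronskian formula shows that

$$\left|e^{-i\omega(t-s)}\bigl(\Phi_{t,s}(z)-\Phi_{t,s}(\tilde z)\bigr)\right|=\frac{|z-\tilde z|}{|v\tilde v|}.$$

For $|z|,|\tilde z|<1$, the function inside the bars on the left is therefore bounded and holomorphic in the upper half-plane. Its modulus is at most $2$ on the real axis, hence everywhere. Continuity extends (4) to the closed disc. QED

Estimates of this kind are familiar from inverse spectral theory [Simon 1999]. We also need two facts about bounded holomorphic functions on the upper half-plane.

First, if such functions tend to $0$ pointwise and boundedly, then their boundary values tend to $0$ weak-$*$ in $L^\infty(\mathbb R)$. The reason is that Poisson kernels span a dense subspace of $L^1$.

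Second, any such function $h$ satisfies

$$\int h(x)g(x)\,dx=\int h(x+i)g(x)\,dx+i\int\!\!\int_0^1h(a+i\eta)\,d\eta\,dg(a). \tag{5}$$

To see this, differentiate $\int h(x+i\eta)g(x)\,dx$ in $\eta$ and integrate by parts.

By (4), the limit $z[u](\omega,t)=\lim_{s\to-\infty}\Phi_{t,s}(z)$ exists for $\eta>0$ and does not depend on $z$. It is bounded and holomorphic in $\omega$. If $u$ vanishes for $t<0$, it equals $\Phi_{t,0}(z_*)$. Using its boundary values, define the response

$$P[u](t)=\int\bigl(z[u]-z_*\bigr)g\,d\omega .$$

**Proposition 2.** *(a) If $u=\tilde u$ on $[t-\tau,t]$, then $|P[u](t)-P[\tilde u](t)|\le C/(1+\tau)$.*

*(b) If $u_n\to u$ locally uniformly on $(-\infty,t]$, then $P[u_n](t)\to P[u](t)$.*

*(c) The functions $P[u]$ have a common modulus of continuity.*

**Proof.** Part (a) follows from (4) and (5). In (b), the bound (4) and continuous dependence give $z[u_n]\to z[u]$ for $\eta>0$, hence weak-$*$ convergence on the real axis. For (c), integrate the inequality $|z(\omega,t)-z(\omega,t')|\le\min(2,(|\omega|+C)|t-t'|)$ against $g$. QED

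For $\ell\ge1$ put

$$f_\ell(\omega,t)=\int\Phi_{t,0}(z)^\ell\,d\bigl(\rho_\omega(0)-\rho_\omega^*\bigr)(z),\qquad f(t)=\int f_1\,g\,d\omega .$$

In the moving frame, the $\ell$th moment of $\rho_\omega(t)$ is $z[u]^\ell+f_\ell$. By (2), every solution therefore satisfies

$$K^{-1}u=P[u]+f . \tag{6}$$

This also holds for $t<0$ if we put $f=0$ there. The initial state enters only through $f$, which we can control without knowing $u$.

**Proposition 3.** *(a) As $d(\rho(0),\rho^*)\to0$, we have $f(t)\to0$ uniformly in $t$ and in the input.*

*(b) If $\rho(0)$ is admissible, then each $f_\ell(\cdot,t)$ tends to $0$ weak-$*$ as $t\to\infty$.*

**Proof.** (a) Write $\Phi=\Phi_{t,0}$. For real $\omega$ and $|z|=|\tilde z|=1$,

$$|\Phi(z)-\Phi(\tilde z)|=\frac{(1-|\beta|^2)|z-\tilde z|}{|1-\beta z|\,|1-\beta\tilde z|}\le\frac{2|z-\tilde z|}{|1-\beta\tilde z|}.$$

Coupling $\rho_\omega(0)$ and $\rho^*_\omega$ optimally gives, for any $\delta>0$,

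$$|f_1|\le2\delta^{-1}W(\rho_\omega(0),\rho^*_\omega)+2m_\delta(\omega),\qquad m_\delta(\omega)=\rho^*_\omega\{|1-\beta z|<\delta\}.$$

The function $\mathrm{Re}(1-\beta z)^{-1/2}$ is positive, and is at least $(2\delta)^{-1/2}$ on the set defining $m_\delta$. Hence

$$m_\delta\le\sqrt{2\delta}\,\mathrm{Re}(1-\beta z_*)^{-1/2}.$$

The last factor is a positive harmonic function of $\omega$. Its value at $\omega=i$ is less than $2$, because $z_*(i)=\sqrt2-1$. So the integral of $m_\delta$ against the Cauchy density $1/\pi(1+\omega^2)$ is at most $2\sqrt{2\delta}$. Since $0\le m_\delta\le1$, absolute continuity gives $\int m_\delta\,g\to0$ as $\delta\to0$, uniformly in $\beta$. This proves (a).

(b) Let $\nu_\omega$ be the non-atomic part of $\rho_\omega(0)$. Admissibility gives

$$f_\ell=\int\bigl(\Phi(z)^\ell-\Phi(z_*)^\ell\bigr)\,d\nu_\omega(z).$$

The Taylor coefficients in $z$ of the integrand are holomorphic in $\omega$, and by (4) they are bounded by $2\ell e^{-\eta t}$. They therefore tend to $0$ weak-$*$. This proves the claim when $\nu_\omega$ is replaced by its $n$th Fejér mean $\nu^n_\omega$.

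On the circle, $\Phi^\ell$ has total variation $2\pi\ell$. So the replacement changes $f_\ell$ by at most $2\pi\ell\sup_I|\nu_\omega(I)-\nu^n_\omega(I)|$, where $I$ ranges over arcs. This bound does not depend on $t$. It tends to $0$ as $n\to\infty$, since $\nu_\omega$ has no atoms. Dominated convergence in $\omega$ completes the proof. QED

## 4. The Stability Theorem

Put $y=z[u]-z_*$. Equation (3) becomes

$$\dot y=-\kappa y-\tfrac12y^2+E(z_*+y;u). \tag{7}$$

Its linearization is $\dot y=-\kappa y+e$, where

$$e=e(\omega;u)=E(z_*;u)=b_1u_1+b_2u_2,\qquad b=(b_1,b_2)=\bigl(-i\omega z_*,\ iz_*(\kappa-1)\bigr).$$

Note that $|e|\le2|u|$. Identify $\mathbb C$ with $\mathbb R^2$, and let $k(\tau)$ be the real $2\times2$ matrix of the map $u\mapsto\int e^{-\kappa\tau}e(\omega;u)\,g\,d\omega$. The linearization of (6) is $K^{-1}u-k*u=f$. Its characteristic matrix is

$$S(\lambda)=K^{-1}I-\int_0^\infty e^{-\lambda\tau}k(\tau)\,d\tau,\qquad \mathrm{Re}\,\lambda>0 .$$

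**Definition.** *The state $\rho^*$ is uniformly linearly stable if:*

*(H1) $S(\lambda)^{-1}$ exists and is bounded on $\mathrm{Re}\,\lambda>0$;*

*(H2) at each jump $a$ of $g$ with $|a|>1$, we have $b(a)S(\lambda)^{-1}\to0$ as $\lambda\to i\Omega_a$ within that half-plane.*

The moving frame multiplies the second column of the usual characteristic matrix by $1+1/\lambda$, which cancels the zero due to rotation. So (H1) is a uniform version of the spectral condition of Dietert et al. [2018]. Condition (H2) is empty when $g$ is continuous.

The next two propositions are proved in Sections 5 and 6.

**Proposition 4.** *If $\rho^*$ is uniformly linearly stable, there are constants $\varepsilon_0,C>0$ with the following property. For every $T>0$ and every input with $u=0$ for $t<0$ and $|u|\le\varepsilon_0$,*

$$\|u\|_{L^2(0,T)}\le C\,\|K^{-1}u-P[u]\|_{L^2(0,T)} .$$

**Proposition 5.** *If $g$ is even and unimodal and $K>K_c$, then $\rho^*$ is uniformly linearly stable.*

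**Theorem.** *Let $g$ be even and unimodal, let $K>K_c$, and let $\rho^*$ be the special positive state. More generally, let $g$ have bounded variation and let $\rho^*$ be any uniformly linearly stable special positive state. For each $\varepsilon>0$ there is $d_0>0$ such that every solution with $d(\rho(0),\rho^*)<d_0$ has the following properties.*

*(a) $\bigl||r(t)|-R\bigr|<\varepsilon$ for all $t\ge0$.*

*(b) If $\rho(0)$ is admissible, then $|r(t)|\to R$. Moreover, the measure $\rho_\omega(t)g(\omega)\,d\omega$ on the cylinder, rotated by $-\varphi(t)$, converges weakly to $\rho^*_\omega g(\omega)\,d\omega$.*

**Proof.** We first show that small unforced solutions with an infinite past are trivial:

$$u=KP[u]\ \text{ and }\ |u|\le\varepsilon_0\ \text{ on }(-\infty,0]\quad\Longrightarrow\quad u=0 . \tag{8}$$

Let $u^T$ equal $u$ on $[-T,0]$ and vanish earlier. On this interval,

$$K^{-1}u^T-P[u^T]=P[u]-P[u^T]=:f^T .$$

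Proposition 2(a) gives $|f^T(\tau-T)|\le C/(1+\tau)$. By Proposition 4, the integral $\int_{-T}^0|u|^2$ is bounded independently of $T$. Since $u$ is uniformly continuous by Proposition 2(c), it follows that $u(t)\to0$ as $t\to-\infty$.

Proposition 2(b) and $P[0]=0$ now give $f^T(\tau-T)\to0$ for each $\tau$ as $T\to\infty$. By dominated convergence, $\|f^T\|_{L^2(-T,0)}\to0$. A second use of Proposition 4 proves (8).

Next fix $\varepsilon_1\in(0,\varepsilon_0]$. We claim that $|u|<\varepsilon_1$ for all time if $d_0$ is small enough. Otherwise there are solutions with $d(\rho^n(0),\rho^*)\to0$, and first times $t_n$ at which $|u_n(t_n)|=\varepsilon_1$. Such times exist because $u_n(0)\to0$. By Proposition 3(a), the forcing terms in (6) tend to $0$ uniformly.

By Proposition 2, a subsequence of the translates $u_n(t_n+\cdot)$ converges locally uniformly on $(-\infty,0]$. The limit satisfies $u=KP[u]$, $|u|\le\varepsilon_1$ and $|u(0)|=\varepsilon_1$, which contradicts (8). Since $\bigl||r|-R\bigr|\le|u|/K$, this proves (a).

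If $\rho(0)$ is admissible, then $f(t)\to0$ by Proposition 3(b). Apply the same compactness argument to the translates of $u$ along any sequence $t_n\to\infty$. By (8) every limit vanishes, so $u(t)\to0$. Then $z[u]\to z_*$ for $\eta>0$, by (4). Hence the moments $z[u]^\ell+f_\ell$ converge weak-$*$ to $z_*^\ell$, which proves (b). QED

**Remark on the hypotheses.** Part (b) fails without a condition on atoms. For even, unimodal $g$ and $R'$ slightly below $R$, we can meet the self-consistency condition by placing a small fraction of the locked oscillators at their unstable phases. The resulting fixed states tend to $\rho^*$ as $R'\to R$.

Part (a) persists if $g$ is replaced by any density $\tilde g$ close to it in $L^1$, since this changes $f$ by at most $\|\tilde g-g\|_{L^1}$.

## 5. The Damped Linearization

We now prove Proposition 4. Assume that $|u|\le\varepsilon$ and that $u$ vanishes outside $[0,T]$; by causality the latter costs nothing. Write $\|\cdot\|$ for the norm of $L^2(0,T)$, and put $f=K^{-1}u-P[u]$. Define

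$$\mathcal Mh(t)=\sup_{\tau>0}\frac1\tau\int_{t-\tau}^t|h|,\qquad U=\mathcal Mu\le\varepsilon .$$

The Hardy–Littlewood theorem gives $\|\mathcal Mh\|\le C\|h\|$ for $h$ vanishing on $t<0$.

### Linear estimates

Our comparison system is

$$\dot Y=-(\kappa+|u|)Y+e,\qquad Y=0\ \text{ for }t\le0 . \tag{9}$$

Its solution is holomorphic in $\omega$. Using (1), it satisfies

$$|Y|\le2,\qquad |Y|\le2U/\sigma\le2DU/\eta . \tag{10}$$

Put $A(t)=\int_0^t|u|$ and $\mathcal R=\int(y-Y)g\,d\omega$. Since $\int Yg\,d\omega=e^{-A}\,k*(e^Au)$, we have

$$e^{-A}S(\partial_t)\,e^Au=f+\mathcal R\quad\text{on }[0,T]. \tag{11}$$

Let $H(\lambda)$ be bounded and holomorphic on $\mathrm{Re}\,\lambda>0$, with values in the operators between two Hilbert spaces. By Plancherel's theorem and causality, $H(\partial_t)$ has norm at most $\sup\|H\|$ on $L^2(0,s)$ for every $s$; see Desoer and Vidyasagar [1975]. The non-increasing weight $e^{-2A}$ is a positive superposition of indicator functions of intervals $(0,s)$. Hence

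$$\|e^{-A}H(\partial_t)e^Ah\|\le\sup\|H\|\;\|h\| . \tag{12}$$

Taking $H=S^{-1}$ in (11) gives

$$\|u\|\le C_1\|f+\mathcal R\| . \tag{13}$$

We also need to measure how strongly $u$ resonates with a drifting frequency $a$. For $|a|>1$ and $0<\gamma\le1$, let

$$\dot F_a=(i\Omega_a-\gamma-|u|)F_a+\gamma\,e(a;u),\qquad F_a=0\ \text{ for }t\le0 . \tag{14}$$

Then $|F_a|\le2\varepsilon$, and (11) gives

$$F_a=e^{-A}H_a(\partial_t)e^A(f+\mathcal R),\qquad H_a(\lambda)=\frac{\gamma\,b(a)S(\lambda)^{-1}}{\lambda+\gamma-i\Omega_a}.$$

Apply (12) with values in $L^2(|dg|)$ on $\{|a|>1\}$. We obtain

$$\Bigl(\int_{|a|>1}\|F_a\|^2|dg|\Bigr)^{1/2}\le\chi(\gamma)\,\|f+\mathcal R\|,\qquad \chi(\gamma)^2=\sup_\lambda\int_{|a|>1}|H_a(\lambda)|^2|dg| . \tag{15}$$

We claim that $\chi(\gamma)\to0$ as $\gamma\to0$. Take $\gamma_n\to0$ and $\lambda_n\to\lambda_\infty$, where the limit may be infinite. The integrands are uniformly bounded. They tend to $0$ at every $a$, except possibly the single point with $i\Omega_a=\lambda_\infty$. That point either has $|dg|$-measure zero or is a jump, where (H2) applies. Dominated convergence proves the claim.

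It remains to estimate $\mathcal R$. By (5), we must compare $y$ and $Y$ on vertical segments in the $\omega$-plane.

### Away from the real axis

We show that there are absolute constants $L\ge1$ and $C$ such that, whenever $\eta>0$ and $\eta\ge LU(t)$,

$$|y|\le CD\,U/\eta,\qquad |y-Y|\le CD\,U^2/\eta^2 . \tag{16}$$

Use the hyperbolic coordinate

$$w=\frac{z-z_*}{1-\bar z_*z},\qquad y=\frac{Dw}{1+\bar z_*w},$$

where $z=z[u]$. The field $E$ generates automorphisms of the disc, so it keeps its form in this coordinate. Equation (7) becomes

$$\dot w=-\kappa w-cw^2+D^{-1}(e+ipw-\bar ew^2). \tag{17}$$

Here $c=\kappa\bar z_*+D/2=(\mathrm{Re}\,z_*)/z_*$, so $|c|\le\sigma$ by (1). The coefficient $p$ is real, and $ip=D\,\partial_zE(z_*;u)+2\bar z_*e$, so $|p|\le6|u|$. It follows that

$$\frac{d}{dt}|w|\le-\sigma|w|(1-|w|)+2D^{-1}|u|(1-|w|^2).$$

Hence $X=(1+|w|)/(1-|w|)$ obeys the linear inequality

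$$\dot X\le\bigl(4D^{-1}|u|-\sigma\bigr)X+\sigma ,$$

with $X=1$ for $t\le0$.

Fix $t$, put $\mu=U(t)/\eta$, and label earlier times as $t-\tau/\sigma$. By (1),

$$B(\tau):=D^{-1}\int_{t-\tau/\sigma}^t|u|\le\mu\tau .$$

For $\mu\le1/32$, integrating the linear inequality gives

$$X(t-\tau/\sigma)\le\int_0^\infty e^{-s+4B(\tau+s)}\,ds\le\frac{e^{4\mu\tau}}{1-4\mu}.$$

Thus $|w|\le C\mu e^{\tau/4}$ at that time. In the same way, (9) gives $|Y|\le2D\mu(1+\tau)$ there.

Subtracting (9) from $D$ times (17), we find

$$\Bigl|\Bigl(\frac d{dt}+\kappa\Bigr)(Dw-Y)\Bigr|\le D\sigma|w|^2+8|u||w|+|u||Y| .$$

Therefore, at time $t$,

$$|Dw-Y|\le D\int_0^\infty e^{-\tau}|w|^2\,d\tau+D\int_0^\infty e^{-\tau}\bigl(8|w|+|Y|\bigr)\,dB(\tau)\le CD\mu^2 .$$

Choose $L\ge32$ so large that $|w(t)|\le\frac12$ whenever $\mu\le1/L$. Then $|y|\le2D|w|$ and $|y-Dw|\le2D|w|^2$, which proves (16).

### Near the real axis

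Put

$$I_a(t)=\int_0^1|y-Y|(a+i\eta,t)\,d\eta .$$

Since $|y-Y|\le4$ everywhere, (16) gives

$$I_a\le CU\quad\text{for all }a. \tag{18}$$

We must improve this to a small multiple of $U$. Let $\varepsilon\le\delta\le1/L$, and fix $t$ with $U=U(t)>0$. The ranges $\eta<\delta U$ and $\eta>U/\delta$ contribute at most $C\delta U$ to $I_a$. Only the range

$$J=[\delta U,\ U/\delta]$$

remains. Constants written $C_\delta$ may depend on $\delta$, but not on $\gamma$, $\varepsilon$, $T$ or $u$.

*Locked frequencies.* Suppose $|a|\le1$ and $0<\eta\le1$. Then $\mathrm{Re}\,\kappa^2>0$ and $|\kappa|^2\ge\eta/2$. So $\sigma\ge\sqrt\eta/2$, and (1) gives $D\le4\sqrt\eta$.

At height $U/\delta$ we know that $|w|\le\frac12$. Both $z[u]$ and $z_*$ map the upper half-plane holomorphically into the disc. By the Schwarz–Pick lemma, their hyperbolic distance is at most $C_\delta$ at every height in $J$. Hence $|y|\le C_\delta D$ there. The same bound holds for $Y$ by (10). We conclude that

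$$I_a\le C\delta U+C_\delta\sqrt\varepsilon\,U\qquad(|a|\le1). \tag{19}$$

*Drifting frequencies.* Choose a compact set $Q\subset\{|a|>1\}$ whose complement in $\{|a|>1\}$ has $|dg|$-measure at most $\delta$. Let $a\in Q$ and $\eta\in J$.

Define $\Lambda$ by $e^{-\delta\Lambda}=\delta^2$, and put $t_1=t-\Lambda/U$. Replacing $u$ by $0$ before time $t_1$ changes each of $y(t)$ and $Y(t)$ by at most $2\delta^2$. This follows from (4) for $y$, and from (9), (10) and $\sigma\ge\eta$ for $Y$. After this replacement, $w(t_1)=Y(t_1)=0$.

On $Q+i[0,1]$ the function $D$ is bounded below, and $z_*$ and $\kappa$ are Lipschitz. Also $|c|\le\sigma\le|\kappa+i\Omega_a|\le C_\delta U$. So by (9) and (17), both $V=Dw$ and $V=Y$ satisfy

$$|\dot V-i\Omega_aV-e(a;u)|\le C_\delta(U+|u|)|V|+C_\delta U|u|\quad\text{on }[t_1,t].$$

Here $U$ still denotes the fixed number $U(t)$. Since $\int_{t_1}^t|u|\le\Lambda$, the integral of $U+|u|$ over this interval is at most $2\Lambda$. Gronwall's inequality gives

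$$|V(t)|\le C_\delta U+C_\delta\sup_{t_1\le s\le t}\Bigl|\int_{t_1}^se^{-i\Omega_as'}e(a;u(s'))\,ds'\Bigr| .$$

By (14),

$$e(a;u)=F_a+\gamma^{-1}\bigl(\dot F_a-i\Omega_aF_a+|u|F_a\bigr).$$

So the supremum is at most $\Lambda\,\mathcal MF_a(t)/U+(4+2\Lambda)\varepsilon/\gamma$. Since $|y|\le2|w|$, the original functions satisfy

$$|y|+|Y|\le4\delta^2+C_\delta\bigl(\varepsilon/\gamma+\mathcal MF_a/U\bigr)\qquad(\eta\in J).$$

The length of $J$ is at most $U/\delta$. Hence

$$I_a\le C\delta U+C_\delta\bigl(\varepsilon U/\gamma+\mathcal MF_a\bigr)\qquad(a\in Q). \tag{20}$$

### Completion of the proof

By (5) and (16),

$$|\mathcal R|\le CU^2+\int I_a\,|dg| . \tag{21}$$

Use (19) on $[-1,1]$, (20) on $Q$, and (18) elsewhere. The maximal theorem and the Cauchy–Schwarz inequality give

$$\|\mathcal R\|\le\bigl(C\delta+C_\delta\sqrt\varepsilon+C_\delta\varepsilon/\gamma\bigr)\|u\|+C_\delta\Bigl(\int_Q\|F_a\|^2|dg|\Bigr)^{1/2}.$$

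Combining this with (13) and (15), we obtain

$$\|\mathcal R\|\le\bigl(C\delta+C_\delta\chi(\gamma)+C_\delta\sqrt\varepsilon+C_\delta\varepsilon/\gamma\bigr)\|f+\mathcal R\| .$$

Choose first $\delta$, then $\gamma$, and finally $\varepsilon=\varepsilon_0$, so that the coefficient is at most $\frac12$. Then $\|\mathcal R\|\le\|f\|$, and (13) gives $\|u\|\le2C_1\|f\|$. QED

## 6. Characteristic Functions for Unimodal Densities

We now prove Proposition 5. Replacing real $\omega$ by $-\omega$ conjugates $z_*$ and $\kappa$. So for even $g$ the matrix $S$ is diagonal. By (2), its entries are

$$S_1=\int z_*\frac{\lambda+z_*}{\lambda+\kappa}\,g\,d\omega,\qquad S_2=(\lambda+1)\int\frac{z_*}{\lambda+\kappa}\,g\,d\omega .$$

In the notation of Mirollo and Strogatz these are $K^{-1}-h_c$ and $(1+1/\lambda)(K^{-1}-h_s)$.

Both kernels are holomorphic in the upper half-plane and are $O(|\omega|^{-2})$ at infinity. Their integrals against a constant therefore vanish, and we may replace $g$ by $g-g_1$, where $g_1=g(1+)$.

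Pair $\omega$ with $-\omega$. For $\omega>1$, use the variable $\Omega=\sqrt{\omega^2-1}$, so that $z_*=i/(\omega+\Omega)$. This gives

$$S_1=2\int_0^1\Bigl(\kappa-\frac{\omega^2}{\lambda+\kappa}\Bigr)(g-g_1)\,d\omega+G_1(\lambda),$$

$$S_2=2\int_0^1\frac{(\lambda+1)\kappa}{\lambda+\kappa}\,(g-g_1)\,d\omega+\Bigl(1+\frac1\lambda\Bigr)G_2(\lambda),$$

where

$$G_j(\lambda)=2\int_0^\infty\frac{\lambda\,\Psi_j(\Omega)}{\lambda^2+\Omega^2}\,d\Omega,\qquad \Psi_1=\frac{\Omega\,(g_1-g(\omega))}{\omega+\Omega},\qquad \Psi_2=\frac\Omega\omega\Psi_1 .$$

By unimodality, each $\Psi_j$ is bounded and non-decreasing, and it vanishes at $0$. Integrating by parts,

$$G_j(\lambda)=2\int_0^\infty\arctan(\lambda/\Omega)\,d\Psi_j(\Omega). \tag{22}$$

For $\mathrm{Re}\,\zeta>0$ we have

$$\mathrm{Re}\arctan\zeta>0,\qquad \mathrm{Im}\arctan\zeta=\tfrac12\log\frac{|\zeta+i|}{|\zeta-i|} .$$

So $\mathrm{Re}\,G_j\ge0$ and $\mathrm{Im}\,G_j\cdot\mathrm{Im}\,\lambda\ge0$. Together these imply $\mathrm{Re}(G_j/\lambda)\ge0$.

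For $0<\omega<1$ we have $g\ge g_1$, and

$$\mathrm{Re}\Bigl(\kappa-\frac{\omega^2}{\lambda+\kappa}\Bigr)\ge\kappa-\frac{\omega^2}\kappa=(\omega\kappa)',\qquad \mathrm{Re}\,\frac{(\lambda+1)\kappa}{\lambda+\kappa}\ge\kappa .$$

Therefore, on the whole right half-plane,

$$\mathrm{Re}\,S_1\ge2\int_{(0,1)}\omega\kappa\,|dg|,\qquad \mathrm{Re}\,S_2\ge2\int_0^1\kappa\,(g-g_1)\,d\omega .$$

Both bounds are positive unless $g$ is constant on $(0,1)$. In that case (2) would give $K=K_c$. This proves (H1).

Finally, suppose $g$ jumps at $a$, with $|a|>1$. Then both measures $d\Psi_j$ have an atom at $|\Omega_a|$. As $\lambda\to i\Omega_a$, this atom makes a divergent contribution to $\mathrm{Im}\,G_j$ in (22), and all other contributions have the same sign. The integrals over $(0,1)$ stay bounded. Hence $|S_1|$ and $|S_2|$ tend to infinity, which proves (H2). QED

**Remark on unbounded densities.** The Theorem also holds for unbounded even, unimodal $g$, where $K_c=0$. Write $g$ as $\min(g,g(\frac12))$, which has bounded variation, plus an integrable function supported in $[-\frac12,\frac12]$. Bounded variation was needed only for Proposition 2(a) and the estimate of $\mathcal R$, and only for small inputs.

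For $|x|\le\frac12$ we have $\sigma\ge\sqrt3/2$. If $|u|\le\varepsilon$ and $\varepsilon$ is small, (7) shows that the disc $|y|\le C\varepsilon$ is forward invariant, and that solutions in it approach one another like $e^{-t/2}$. It also shows that $y-Y$ is driven by a term of size $C\varepsilon(|y|+|Y|)$, so $|y-Y|\le C\varepsilon U$. These bounds supply both estimates for the integrable part. The proof of Proposition 5 is unchanged.

## 7. Stability in the Strong Metric

The Theorem controls the order parameter and weak limits. For one natural class of perturbations we can also control the metric $d$, which compares the oscillators frequency by frequency. Suppose that a fraction $\alpha$ of the population is redistributed according to a state $\nu$, so that

$$\rho(0)=(1-\alpha)\rho^*+\alpha\nu,\qquad \int\sum_{\ell\ge1}\frac{|\hat\nu_\omega(\ell)|^2}{\ell}\,g\,d\omega<\infty , \tag{23}$$

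where $\hat\nu_\omega(\ell)=\int z^\ell d\nu_\omega$. Any $\nu$ with a bounded density is allowed.

**Proposition 6.** *Let $g$ have bounded variation, let $\rho^*$ be uniformly linearly stable, and fix $\nu$ as in (23). For small $\alpha$,*

$$\int_0^\infty\bigl(|r(t)|-R\bigr)^2dt\le C\alpha^2 .$$

*Moreover, the $d$-distance from $\rho(t)$ to the circle of rotations of $\rho^*$ tends to $0$ as $\alpha\to0$, uniformly in $t\ge0$.*

**Proof.** Write $\Phi_{t,0}(z)=\sum_{\ell\ge0}a_\ell(t)z^\ell$. Then

$$f=\alpha\int\bigl(a_0-z[u]\bigr)g\,d\omega+\alpha\int\sum_{\ell\ge1}a_\ell\,\hat\nu_\omega(\ell)\,g\,d\omega .$$

By (4) and (5), the first integral is $O(1/(1+t))$. We bound the second by duality; the result is an analogue of the energy estimate of Dietert [2016, 2017].

For real $\omega$ we have $a_\ell=a_1\beta^{\ell-1}$ for $\ell\ge1$, with $|a_1|=1-|\beta|^2$ and $\Phi_{t,0}(\bar\beta)=0$. The chain rule gives, for $t\ge s$,

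$$\sum_{\ell\ge1}\ell\,a_\ell(t)\overline{a_\ell(s)}=\frac{a_1(t)\overline{a_1(s)}}{\bigl(1-\beta(t)\overline{\beta(s)}\bigr)^2}=\Phi'_{t,s}(0).$$

The right side is holomorphic in $\omega$, and by (4) it is bounded by $2e^{-\eta(t-s)}$. So Poisson's formula gives, for any compactly supported $h\in L^2(0,\infty)$,

$$\int\sum_{\ell\ge1}\ell\,\Bigl|\int ha_\ell\,dt\Bigr|^2\frac{\eta^2\,d\omega}{\omega^2+\eta^2}\le4\pi\eta\iint_{t>s}|h(t)h(s)|\,e^{-\eta(t-s)}\,ds\,dt\le4\pi\|h\|_{L^2}^2 .$$

Let $\eta\to\infty$. Since $g$ is bounded, the Cauchy–Schwarz inequality and (23) give $\|f\|_{L^2(0,\infty)}\le C\alpha$.

The proof of the Theorem shows that $\sup|u|\to0$ as $\alpha\to0$. Proposition 4 therefore gives $\|u\|_{L^2(0,\infty)}\le C\alpha$, which implies the first claim.

In the moving frame, $\rho_\omega(t)$ is within $2\alpha$ of the Poisson measure centered at $z_*+y$. For the second claim it thus suffices to show that $y\to0$ in measure, uniformly in $t$. On compact subsets of $(-1,1)$, equation (7) gives $|y|\le C\sup|u|$.

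For real $|\omega|>1$ we have $\sigma=c=0$ and $\bar z_*=-z_*$. So (17) gives

$$-\frac d{dt}\log(1-|w|^2)=2\,\mathrm{Re}\,Z,\qquad Z=\frac{\bigl(\tfrac12(\bar u-uz_*^2)-iu_2z_*\bigr)\,y}{(1+z_*^2)(1+z_*z[u])}.$$

Let $\psi\ge0$ be smooth, with compact support in $\{|x|>1\}$. The function $Z$ is holomorphic in $\omega$. By (16) and $|y|\le2$, it satisfies $|Z|\le C|u|U/\eta$ above the support of $\psi$, for $0<\eta\le1$.

Put $j(\eta)=\int\psi(x)Z(x+i\eta)\,dx$. Moving derivatives onto $\psi$ shows that $j$, $j'$ and $j''$ obey the same bound. Hence

$$|j(0)|=\Bigl|j(1)-j'(1)+\int_0^1\eta\,j''(\eta)\,d\eta\Bigr|\le C|u|U .$$

Integrating in time gives $\int\psi|w|^2dx\le C\|u\|_{L^2}^2\le C\alpha^2$ for all $t$. Since $|y|\le2|w|$, the proof is complete. QED

## 8. Concluding Remarks

For even, unimodal densities, the local stability of Kuramoto's supercritical branch needs no further hypothesis on the density. The nonlinear terms do not destabilize the neutral spectrum. They leave the amplitude of the order parameter near $R$ for all nearby states, and it relaxes to $R$ for all nearby admissible ones. Jumps in the density make the linear response diverge, but this divergence suppresses exactly the components of the perturbation that would make the nonlinear error large.

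Several questions remain. We have not shown that the phase $\varphi(t)$ converges, as it does in the smooth theory. We have proved stability in the metric $d$ only for the perturbations (23). The Theorem does not cover the degenerate states that exist at $K=K_c$ when $g$ is flat near $0$. Most importantly, it is local. It does not decide whether typical initial states far from $\rho^*$ approach partial locking for every even, unimodal density.
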